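# Simplicity of dynamical degrees in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a dominant meromorphic self-map of a compact Kähler manifold whose dynamical degrees satisfy $\lambda_p^2>\lambda_{p-1}\lambda_{p+1}$. We prove that $\lambda_p^{-n}(f^n)^*$ converges on $H^{2p}$ to an operator of rank one, with a sharp error term. If $f$ is $p$-stable, then $\lambda_p$ is a simple eigenvalue on $H^{p,p}$ and all other eigenvalues have modulus at most $\sqrt{\lambda_{p-1}\lambda_{p+1}}$. Truong proved this for $p=1$. It follows that every cohomologically hyperbolic automorphism has simple action on cohomology. In arbitrary characteristic we prove analogues for numerical cycle classes and, for endomorphisms, for $\ell$-adic cohomology.

## 1. Introduction

We work in either of two settings, with $k=\dim X\ge2$.

* **(K)** $X$ is a compact connected Kähler manifold, $\omega$ is a Kähler class, $f$ is a dominant meromorphic self-map, and $V^j=H^{2j}(X,\mathbb R)$.
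* **(P)** $X$ is a smooth irreducible projective variety over an algebraically closed field of any characteristic, $\omega$ is an ample divisor, $f$ is a dominant rational self-map, and $V^j=N^j(X)_{\mathbb R}$ is the space of numerical cycle classes of codimension $j$.

The pullback $(f^n)^*$ is the action of the graph of $f^n$. Put $d_j(n)=(f^n)^*(\omega^j)\cdot\omega^{k-j}$. By [DS1] in (K), and by [Tr2, Da] in (P), there is a constant $C$ with
$$d_j(n+m)\le C\,d_j(n)\,d_j(m).\tag{1.1}$$
Hence the dynamical degrees $\lambda_j=\lim d_j(n)^{1/n}$ exist, and $d_j(n)\ge\lambda_j^n/C$. They form a log-concave sequence in $j$. The map is *$p$-stable* if $(f^n)^*=(f^*)^n$ for all $n$, on $H^{p,p}(X)$ in (K) and on $V^p$ in (P).

Throughout, $1\le p\le k-1$ and
$$q=k-p,\qquad \tau=\sqrt{\lambda_{p-1}\lambda_{p+1}},\qquad e(n)=\sqrt{d_{p-1}(n)\,d_{p+1}(n)}.$$
Thus $e(n)^{1/n}\to\tau\le\lambda_p$.

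### Previous results

Assume $\lambda_p>\tau$.

* For $p=1$ and $f$ 1-stable, Truong [Tr1] proved that $\lambda_1$ is a simple eigenvalue of $f^*$ on $H^{1,1}$, and the only one of modulus greater than $\tau$. He proved the same on $N^1$ in characteristic zero. The surface case is due to Diller and Favre [DiF].
* For $p=1$ without stability, a spectral gap on spaces of divisor classes over all birational models was obtained by Boucksom, Favre and Jonsson [BFJ] for surfaces. Dang and Favre [DaF] obtained it for projective varieties in characteristic zero.
* For endomorphisms and any $p$, Hu and Jiang [HJ, Theorem 1.2] proved that the eigenvalues of modulus $\lambda_p$ have no nontrivial Jordan blocks. They note that their theorem does not give the simplicity of $\lambda_p$ [HJ, Remark 1.4].
* For any $p$, in both settings, Hu [Hu, Theorem 1.5] proved that $d_p(n)=\kappa\lambda_p^n+O(\eta^n)$ for some $\kappa>0$ and every $\eta>\tau$.

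Separately, for any surjective endomorphism in (P), Xie [Xie] proved that $\lambda_p$ is the spectral radius of $f^*$ on $\ell$-adic $H^{2p}$.

To my knowledge these are the strongest general results. Those valid for all $p$ do not determine the multiplicity of $\lambda_p$, even for an automorphism of a fourfold with $p=2$.

### New results

**Theorem 1.** *In setting (K) or (P), assume $\lambda_p^2>\lambda_{p-1}\lambda_{p+1}$.*

*(a) There are nonzero pseudo-effective classes $\theta^+\in V^p$ and $\theta^-\in V^q$ such that, for every $\alpha\in V^p$,*
$$(f^n)^*\alpha=\lambda_p^n\,(\alpha\cdot\theta^-)\,\theta^++O\Big(\sqrt{d_{p-1}(n)\,d_{p+1}(n)}\Big).$$
*No stability is assumed here.*

*(b) If $f$ is $p$-stable, then $\lambda_p$ is a simple root of the characteristic polynomial of $f^*$ on $H^{p,p}(X)$ in (K), or on $N^p(X)_{\mathbb R}$ in (P). Every other root has modulus at most $\sqrt{\lambda_{p-1}\lambda_{p+1}}$. If $f$ is holomorphic, the same holds on all of $H^{2p}(X,\mathbb C)$.*

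**Sharpness.** Let $X=E^k$ for a complex elliptic curve $E$, and let $f=\operatorname{diag}(n_1,\dots,n_k)$ with integers $n_1\ge\dots\ge n_k\ge1$. Then $\lambda_j=(n_1\cdots n_j)^2$ and $e(n)\asymp\tau^n$. The class of
$$dz_1\wedge d\bar z_1\wedge\dots\wedge dz_{p-1}\wedge d\bar z_{p-1}\wedge dz_p\wedge d\bar z_{p+1}$$
has eigenvalue $\tau$. So if $n_p>n_{p+1}$, the error term in (a) and the bound in (b) are attained. If $n_p=n_{p+1}$, then $\lambda_p=\tau$ is a multiple eigenvalue.

A map is *cohomologically hyperbolic* if one of its dynamical degrees is larger than all the others. It has *simple action on cohomology* if, in addition, this degree is a simple eigenvalue and the only eigenvalue of maximal modulus. This additional condition is a standing hypothesis in much of complex dynamics; see [DS3, dTD, LZ]. For holomorphic maps it is automatic.

**Corollary 2.** *Every cohomologically hyperbolic surjective holomorphic self-map of a compact Kähler manifold has simple action on $H^*(X,\mathbb C)$.*

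An automorphism with simple action has a unique measure of maximal entropy, which is mixing and hyperbolic [DS2, dTD]. By the preprint [LZ], its saddle periodic points equidistribute towards this measure. These conclusions therefore hold for all cohomologically hyperbolic automorphisms, as predicted by Guedj's conjecture [Gu, Conjecture 3.2].

**Theorem 3.** *In setting (P), let $f$ be a surjective endomorphism with $\lambda_p>\tau$. Fix a prime $\ell$ different from the characteristic and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Then $\lambda_p$ is a simple eigenvalue of $f^*$ on $H^{2p}_{\text{ét}}(X,\overline{\mathbb Q}_\ell)$. Every other eigenvalue has modulus at most $\sqrt{\lambda_p\tau}<\lambda_p$.*

I do not know whether $\sqrt{\lambda_p\tau}$ can be replaced by $\tau$ in positive characteristic.

The arguments of [HJ, Hu] apply the Hodge index theorem to products of $(1,1)$-classes, and such products need not span $H^{p,p}$. Our main tool is an inequality for arbitrary closed forms. We omit wedge signs.

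**Theorem 4.** *Let $a,b$ be Kähler forms on a compact connected complex manifold $M$ of dimension $k=p+q$, and put $I_j=\int_Ma^jb^{k-j}$. Let $\alpha,\beta$ be smooth closed real forms of degrees $2p,2q$, with pointwise norms $|\alpha|_a\le1$ and $|\beta|_b\le1$. Then*
$$\left|\int_M\alpha\beta-\frac1{I_p}\int_M\alpha b^q\int_Ma^p\beta\right|\le C_k\sqrt{I_{p-1}I_{p+1}},$$
*where $C_k$ depends only on $k$.*

To prove it, we replace $\alpha$ and $\beta$ by $(1,1)$-forms that need not be closed but still obey a Hodge index theorem.

## 2. A lemma on Lorentzian forms

Call a symmetric bilinear form on a real vector space *Lorentzian* if it is not positive definite on any plane. The following is a variant, for vectors with no positivity, of the Ptolemy estimate used in [HJ, Hu].

**Lemma 5.** *Let $\langle\,,\rangle$ be Lorentzian, and suppose that $A=\langle a,a\rangle$, $B=\langle b,b\rangle$ and $I=\langle a,b\rangle$ are positive. Suppose that, for some $K\ge1$,*
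$$|\langle x,x\rangle|,\,|\langle x,a\rangle|\le KA,\qquad|\langle y,y\rangle|,\,|\langle y,b\rangle|\le KB,\qquad|\langle x,b\rangle|,\,|\langle a,y\rangle|\le KI.$$
*Then*
$$\left|\langle x,y\rangle-\frac{\langle x,b\rangle\langle a,y\rangle}{I}\right|\le8K^2\sqrt{AB}.$$

*Proof.* Dividing $a,x$ by $\sqrt A$ and $b,y$ by $\sqrt B$, we may assume $A=B=1$. Put
$$x'=x-\frac{\langle x,b\rangle}{I}a,\qquad y'=y-\frac{\langle a,y\rangle}{I}b,\qquad w=a+b.$$
The quantity to be bounded is $|\langle x',y'\rangle|$. Since $\langle w,w\rangle\ge2$, the form is negative semidefinite on $w^\perp$. Therefore
$$N(z,z')=\frac{\langle z,w\rangle\langle z',w\rangle}{\langle w,w\rangle}-\langle z,z'\rangle$$
is positive semidefinite.

As $\langle x',b\rangle=0$, we have $|\langle x',w\rangle|=|\langle x',a\rangle|\le2K$. Also $|\langle x',x'\rangle|\le4K^2$, so $N(x',x')\le6K^2$. The same bounds hold for $y'$. Cauchy–Schwarz gives $|N(x',y')|\le6K^2$, and hence $|\langle x',y'\rangle|\le8K^2$. ∎

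## 3. Proof of Theorem 4

In this section $C$ and all implied constants depend only on $k$.

### 3.1. Pointwise estimates

Work at one point of $M$, and put
$$\mu_j=a^jb^{k-j},\qquad\Omega=a^{p-1}b^{q-1},\qquad Q(x,y)=\frac{xy\,\Omega}{\mu_p}$$
for real $(1,1)$-forms $x,y$. By Alexandrov's theorem on mixed discriminants, which is the linear mixed Hodge–Riemann relation in bidegree $(1,1)$ (see [Ti, DN]), $Q$ is nondegenerate of signature $(1,k^2-1)$. We have
$$Q(a,b)=1,\qquad A:=Q(a,a)=\frac{\mu_{p+1}}{\mu_p},\qquad B:=Q(b,b)=\frac{\mu_{p-1}}{\mu_p}.$$
By nondegeneracy, there are unique real $(1,1)$-forms $\hat\alpha,\hat\beta$ such that
$$z\,\hat\alpha\,\Omega=z\,\alpha\,b^{q-1},\qquad z\,\hat\beta\,\Omega=z\,a^{p-1}\beta\qquad\text{for all real $(1,1)$-forms }z.\tag{3.1}$$
The next two lemmas are uniform in $a$ and $b$, however far apart these metrics are.

**Lemma 6.** *We have*
$$|Q(\hat\alpha,b)|\le C,\qquad|Q(\hat\alpha,a)|\le CA,\qquad|Q(\hat\alpha,\hat\alpha)|\le CA,$$
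$$|Q(\hat\beta,a)|\le C,\qquad|Q(\hat\beta,b)|\le CB,\qquad|Q(\hat\beta,\hat\beta)|\le CB.$$

*Proof.* By symmetry it suffices to treat $\hat\alpha$, which depends only on the component $\alpha^{p,p}$.

Products of $p$ real $(1,1)$-forms span the real $(p,p)$-forms. By polarization, so do the powers $y^p$ with $y$ in any nonempty open set. Fixing a basis of such powers in $a$-orthonormal coordinates, we get
$$\alpha^{p,p}=\sum_ic_i\,y_i^p,\qquad0\le y_i\le a,\qquad\sum_i|c_i|\le C.\tag{3.2}$$
The first two bounds follow, because $0\le y_i^pb^q\le\mu_p$ and $0\le y_i^p\,a\,b^{q-1}\le\mu_{p+1}$.

For the third bound, let $m=p+1$ and $P(z)=z^mb^{q-1}/\mu_{p+1}$. For real $z$, the monic polynomial $t\mapsto P(z+ta)$ has only real roots. This is a case of Gårding's theory of hyperbolic polynomials [Gå], and we recall the argument.

Suppose $\operatorname{Im}t>0$. A matrix with positive definite imaginary part is invertible. Hence all zeros of $s\mapsto(z+ta+sb)^k$ lie in the half-plane $\operatorname{Im}s<0$. By the Gauss–Lucas theorem, its $(q-1)$-st derivative does not vanish at $s=0$. That is, $P(z+ta)\ne0$. Complex conjugation handles $\operatorname{Im}t<0$.

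Write $P(z+ta)=\prod_{i=1}^m(t+\rho_i(z))$, with real $\rho_i(z)$. The coefficients of $t^{m-1}$ and $t^{m-2}$ give
$$\|z\|^2:=\sum_i\rho_i(z)^2=m^2\,\frac{Q(z,a)^2}{A^2}-m(m-1)\,\frac{Q(z,z)}A.\tag{3.3}$$
This is a nonnegative quadratic form in $z$, so $\|\cdot\|$ is a seminorm. Moreover $|P(z)|=\prod|\rho_i(z)|\le\|z\|^m$. The polarization formula then yields
$$\left|\frac{z_1\cdots z_m\,b^{q-1}}{\mu_{p+1}}\right|\le\frac{m^m}{m!}\,\|z_1\|\cdots\|z_m\|.\tag{3.4}$$

If $0\le y\le a$, then $Q(y,y)\ge0$ and $0\le Q(y,a)\le A$, so $\|y\|\le m$. Now (3.1), (3.2) and (3.4) give
$$|Q(\hat\alpha,z)|\le CA\,\|z\|\qquad\text{for all }z.$$
Take $z=\hat\alpha$ and put $r=|Q(\hat\alpha,\hat\alpha)|/A$. By (3.3) and the second bound,
$$r^2\le C\|\hat\alpha\|^2\le C(1+r).$$
Hence $r\le C$. ∎

**Lemma 7.** *We have $|\alpha\beta-\hat\alpha\hat\beta\,\Omega|\le C\sqrt{\mu_{p-1}\mu_{p+1}}$.*

*Proof.* Put $u=Q(\hat\alpha,b)=\alpha b^q/\mu_p$ and $v=Q(a,\hat\beta)=a^p\beta/\mu_p$. Lemmas 5 and 6 give
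$$Q(\hat\alpha,\hat\beta)=uv+O(\sqrt{AB}).$$
It remains to prove that $\alpha\beta/\mu_p=uv+O(\sqrt{AB})$.

Choose coordinates in which $b=\sum i\,dz_j\,d\bar z_j$ and $a=\sum t_j\,i\,dz_j\,d\bar z_j$, with $t_1\ge\dots\ge t_k>0$. Put $T=t_1\cdots t_p$ and $\rho=t_{p+1}/t_p$. Then $\mu_j\asymp t_1\cdots t_j\,b^k$. In particular $\mu_p\asymp Tb^k$ and $AB\asymp\rho$.

Write $t_J=\prod_{j\in J}t_j$. Since $|\alpha|_a\le1$,
$$\alpha=\sum_{|J|+|L|=2p}\alpha_{JL}\sqrt{t_Jt_L}\;dz_J\,d\bar z_L,\qquad|\alpha_{JL}|\le C.$$
The number $t_Jt_L$ is a product of $2p$ entries of the list $t_1,t_1,\dots,t_k,t_k$. It is therefore at most $\rho T^2$ unless $J=L=\{1,\dots,p\}$.

The form $a^p$ has an expansion of the same kind, whose term for $J=L=\{1,\dots,p\}$ is $p!\,T\prod_{j\le p}i\,dz_j\,d\bar z_j$. Subtracting a multiple of $a^p$ to cancel this term of $\alpha$, we obtain
$$\alpha=c\,a^p+\gamma,\qquad|c|\le C,\qquad|\gamma|_b\le CT\sqrt\rho.$$
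As $|\beta|_b\le1$, it follows that $u=c+O(\sqrt\rho)$ and $\alpha\beta/\mu_p=cv+O(\sqrt\rho)$. Since $|v|\le C$, the lemma follows. ∎

### 3.2. Integration

For smooth real $(1,1)$-forms on $M$, put $\langle x,y\rangle=\int_Mxy\,\Omega$. Let
$$\mathcal H=\{x:\ \langle x,dd^c\phi\rangle=0\text{ for all }\phi\in C^\infty(M,\mathbb R)\}.$$
The forms $\hat\alpha,\hat\beta$ are smooth, since $Q$ is smooth and everywhere nondegenerate. By Stokes' theorem and (3.1), all of $a,b,\hat\alpha,\hat\beta$ belong to $\mathcal H$.

The usual proof of the Hodge index theorem by solving a Laplace equation (compare [DN, Xia]) works on this larger space.

**Lemma 8.** *The form $\langle\,,\rangle$ is Lorentzian on $\mathcal H$.*

*Proof.* It suffices to show that $\langle x,x\rangle\le0$ whenever $x\in\mathcal H$ and $\langle x,a\rangle=0$.

The $(k-1,k-1)$-form $a\Omega$ is closed and strictly positive. So the operator $\phi\mapsto dd^c\phi\;a\Omega/\mu_p$ is elliptic and self-adjoint in $L^2(\mu_p)$. Its kernel consists of the constants, because $M$ is connected. Since $\int xa\Omega=0$, there is a smooth real $\phi$ with
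$$(x+dd^c\phi)\,a\,\Omega=0.$$
The signature of $Q$ gives $(x+dd^c\phi)^2\,\Omega\le0$ at every point. Both $x$ and $dd^c\phi$ lie in $\mathcal H$, so the integral of this form is $\langle x,x\rangle$. ∎

*Proof of Theorem 4.* We have $\langle a,a\rangle=I_{p+1}$, $\langle b,b\rangle=I_{p-1}$ and $\langle a,b\rangle=I_p$. Integrate the bounds of Lemma 6 against $\mu_p$. This gives the hypotheses of Lemma 5 on $\mathcal H$, with $x=\hat\alpha$, $y=\hat\beta$ and $K=C$. Hence
$$\langle\hat\alpha,\hat\beta\rangle=\frac1{I_p}\int\alpha b^q\int a^p\beta+O\big(\sqrt{I_{p-1}I_{p+1}}\big).$$
By Lemma 7 and Cauchy–Schwarz,
$$\Big|\int\alpha\beta-\langle\hat\alpha,\hat\beta\rangle\Big|\le C\int\sqrt{\mu_{p-1}\mu_{p+1}}\le C\sqrt{I_{p-1}I_{p+1}}.\qquad∎$$

## 4. Irreducible correspondences are almost of rank one

In (K), a *space* is a compact connected Kähler manifold, and a *class of codimension $j$* is an element of $H^{2j}(\cdot,\mathbb R)$.

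In (P), a *space* is an irreducible projective variety, possibly singular. A *class of codimension $j$* is a real polynomial of weight $j$ in Chern classes of vector bundles. On a smooth projective variety every cycle class is of this form [Fu, Example 15.2.16].

**Proposition 9.** *Let $Y$ be a space of dimension $k=p+q$, with a nef and big class $\omega_Y$. Let $\alpha,\alpha'$ be classes of codimension $p$ on $Y$, and $\beta,\beta'$ classes of codimension $q$. There is a constant $C$ with the following property.*

*For every space $M$ of dimension $k$ and all surjective morphisms $g,h:M\to Y$, put*
$$[\alpha,\beta]=g^*\alpha\cdot h^*\beta,\qquad I_j=g^*\omega_Y^j\cdot h^*\omega_Y^{k-j}.$$
*Then*
$$\big|[\alpha,\beta][\alpha',\beta']-[\alpha,\beta'][\alpha',\beta]\big|\le C\,I_p\sqrt{I_{p-1}I_{p+1}}.\tag{4.1}$$

*Proof.* All constants below are independent of $(M,g,h)$. The classes $g^*\omega_Y$ and $h^*\omega_Y$ are nef and big, so $I_j>0$. Put $E=\sqrt{I_{p-1}I_{p+1}}$. The Khovanskii–Teissier inequality gives $E\le I_p$.

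If $\omega_Y'$ is another nef and big class, then $C\omega_Y-\omega'_Y$ and $C\omega_Y'-\omega_Y$ are pseudo-effective for large $C$. Their pullbacks by $g$ and $h$ are pseudo-effective, so they have nonnegative product with any $k-1$ nef classes. Thus changing $\omega_Y$ changes each $I_j$ by a bounded factor, and we may choose $\omega_Y$ freely.

*Setting (K).* Take $\omega_Y$ to be a Kähler form, and represent the four classes by fixed smooth closed forms. Let $\omega_M$ be a Kähler form on $M$. For $\epsilon>0$, put
$$a=g^*\omega_Y+\epsilon\omega_M,\qquad b=h^*\omega_Y+\epsilon\omega_M.$$
The maps $g:(M,a)\to(Y,\omega_Y)$ and $h:(M,b)\to(Y,\omega_Y)$ are 1-Lipschitz. Hence $|g^*\alpha|_a\le C$ and $|h^*\beta|_b\le C$. Apply Theorem 4 and let $\epsilon\to0$:
$$[\alpha,\beta]=\frac{[\alpha,\omega_Y^q]\,[\omega_Y^p,\beta]}{I_p}+O(E).$$
By Lemma 6, both factors in the numerator are $O(I_p)$. The same holds for the other three pairs. In (4.1) the main terms cancel, leaving $O(I_pE+E^2)=O(I_pE)$.

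*Setting (P).* We may replace $Y$ by a fixed birational model $Y'\to Y$, and $M$ by a birational model on which $g$ and $h$ lift to $Y'$. This does not change the intersection numbers.

Take for $Y'$ the closure of a rational section of the fibre product of the flag bundles of the vector bundles involved. On $Y'$ these bundles have filtrations with line bundle quotients. So our four classes become linear combinations of products of ample divisors. The determinant in (4.1) is linear in each of the four classes. We may therefore assume that $\omega_Y$ is ample and
$$\alpha=a_1\cdots a_p,\quad\alpha'=a_1'\cdots a_p',\quad\beta=b_1\cdots b_q,\quad\beta'=b_1'\cdots b_q',$$
with all factors ample.

Pull the $a_i,a_i'$ back by $g$ and the $b_j,b_j'$ by $h$, keeping the same letters. Any product of $l$ divisors of the first kind and $k-l$ of the second kind is $\asymp I_l$. For $0\le i\le p$ and $0\le j\le q$, set
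$$m_{ij}=a_1'\cdots a_i'\,a_{i+1}\cdots a_p\cdot b_1'\cdots b_j'\,b_{j+1}\cdots b_q\asymp I_p.$$

For $i,j\ge1$, the four products $m_{ij}$, $m_{i-1,j}$, $m_{i,j-1}$, $m_{i-1,j-1}$ have $k-2$ nef factors in common. Intersection with these factors is a Lorentzian form on $N^1(M)_{\mathbb R}$, by the Hodge index theorem, which holds in every characteristic (see [La, §1.6]). Lemma 5, with $(a,x,b,y)=(a_i,a_i',b_j,b_j')$, gives
$$\frac{m_{ij}\,m_{i-1,j-1}}{m_{i,j-1}\,m_{i-1,j}}=1+O(E/I_p).$$
The product over all $i,j\ge1$ telescopes to
$$\frac{m_{pq}\,m_{00}}{m_{p0}\,m_{0q}}=1+O(E/I_p).$$
This gives (4.1). ∎

## 5. Proofs of Theorem 1 and Corollary 2

Write $\lambda=\lambda_p$ and $d(n)=d_p(n)$. Fix $\alpha\in V^p$ and $\beta\in V^q$, and put $c_n(\alpha,\beta)=(f^n)^*\alpha\cdot\beta$. Implied constants are independent of $n$.

**Step 1: four estimates.** Let $Y$ be the graph of $f$; in (K), take a Kähler desingularization of it. Let $\pi,\varphi:Y\to X$ be the projections, so that $f=\varphi\circ\pi^{-1}$. Put $\omega_Y=\pi^*\omega$.

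For $n\ge1$, let $M$ be the graph of $\pi^{-1}f^n\pi$, again desingularized in (K). Let $h,g:M\to Y$ be its projections to the source and the target. Then $I_j=d_j(n)$. If $\delta=\lambda_k$ denotes the degree of $f$, the projection formula gives
$$\begin{aligned}
[\pi^*\alpha,\pi^*\beta]&=c_n(\alpha,\beta),&[\varphi^*\alpha,\pi^*\beta]&=c_{n+1}(\alpha,\beta),\\
[\pi^*\alpha,\varphi^*\beta]&=\delta\,c_{n-1}(\alpha,\beta),&[\varphi^*\alpha,\varphi^*\beta]&=\delta\,c_n(\alpha,\beta).
\end{aligned}$$
For example, $(\varphi h,\pi g)$ maps $M$ onto the graph of $f^{n-1}$ with degree $\delta$.

Apply Proposition 9 to the four quadruples
$$(\pi^*\omega^p,\varphi^*\omega^p;\ \pi^*\omega^q,\varphi^*\omega^q),\qquad(\pi^*\omega^p,\varphi^*\omega^p;\ \pi^*\beta,\pi^*\omega^q),$$
$$(\pi^*\alpha,\pi^*\omega^p;\ \pi^*\omega^q,\varphi^*\omega^q),\qquad(\pi^*\alpha,\pi^*\omega^p;\ \pi^*\beta,\pi^*\omega^q).$$
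These do not depend on $n$. We obtain, respectively,
$$d(n)^2-d(n-1)\,d(n+1)=O\big(d(n)e(n)\big),\tag{5.1}$$
$$c_n(\omega^p,\beta)\,d(n+1)-c_{n+1}(\omega^p,\beta)\,d(n)=O\big(d(n)e(n)\big),\tag{5.2}$$
$$c_n(\alpha,\omega^q)\,d(n-1)-c_{n-1}(\alpha,\omega^q)\,d(n)=O\big(d(n)e(n)\big),\tag{5.3}$$
$$c_n(\alpha,\beta)\,d(n)-c_n(\alpha,\omega^q)\,c_n(\omega^p,\beta)=O\big(d(n)e(n)\big).\tag{5.4}$$

**Step 2: the degree sequence.** Estimate (5.1), and the way it is used in this step, are due to Hu [Hu]. We keep track of the exact error.

Put $\varepsilon_n=e(n)/\lambda^n$. By (1.1), $\varepsilon_{n+m}\le C\varepsilon_n\varepsilon_m$. Also $\varepsilon_n^{1/n}\to\tau/\lambda<1$. Hence
$$\sum_{m\ge n}\varepsilon_m=O(\varepsilon_n).\tag{5.5}$$

Let $\xi_n=\log\big(d(n+1)/d(n)\big)$. Since $d(n)\ge\lambda^n/C$, estimate (5.1) gives $\xi_n-\xi_{n-1}=O(\varepsilon_n)$. So $\xi_n$ converges, necessarily to $\log\lambda$. By (5.5), $\xi_n=\log\lambda+O(\varepsilon_n)$. Summing once more, we find $\kappa>0$ with
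$$d(n)=\kappa\lambda^n\big(1+O(\varepsilon_n)\big).\tag{5.6}$$

**Step 3: proof of (a).** Divide (5.2) by $d(n)d(n+1)$, and (5.3) by $d(n-1)d(n)$. The sequences $c_n(\omega^p,\beta)/d(n)$ and $c_n(\alpha,\omega^q)/d(n)$ then have increments $O(\varepsilon_n)$. By (5.5), there are linear forms $L^+$ on $V^q$ and $L^-$ on $V^p$ such that
$$\frac{c_n(\omega^p,\beta)}{d(n)}=L^+(\beta)+O(\varepsilon_n),\qquad\frac{c_n(\alpha,\omega^q)}{d(n)}=L^-(\alpha)+O(\varepsilon_n).$$
They satisfy $L^+(\omega^q)=L^-(\omega^p)=1$. Now (5.4) and (5.6) give
$$c_n(\alpha,\beta)=\kappa\lambda^nL^-(\alpha)L^+(\beta)+O(e(n)).$$

The spaces $V^p$ and $V^q$ are finite-dimensional and dual to each other. So (a) holds, with $\theta^+$ representing $L^+$ and $\theta^-$ representing $\kappa L^-$. These classes are nonzero. They are pseudo-effective because
$$\theta^+=\lim\frac{(f^n)^*(\omega^p)}{d(n)},\qquad\theta^-=\lim\frac{(f^n)_*(\omega^q)}{\lambda^n}.$$

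**Step 4: proof of (b).** Let $W$ be $H^{p,p}(X,\mathbb R)$, $N^p(X)_{\mathbb R}$ or $H^{2p}(X,\mathbb R)$, according to the case. Let $S=f^*|_W$. By stability and (a),
$$S^n=\lambda^n\Pi+O(e(n)),\qquad\Pi(\alpha)=(\alpha\cdot\theta^-)\,\theta^+.$$
The operator $\Pi$ has rank one on $W$, since $\omega^p\cdot\theta^-=\kappa\neq0$. As $\Pi=\lim\lambda^{-n}S^n$, it satisfies $\Pi^2=\Pi$ and $S\Pi=\Pi S=\lambda\Pi$.

Therefore $W=\mathbb R\theta^+\oplus\ker\Pi$ is an $S$-invariant decomposition, and $S\theta^+=\lambda\theta^+$. On $\ker\Pi$ we have $\|S^n\|=O(e(n))$, so the spectral radius there is at most $\tau$. ∎

*Proof of Corollary 2.* Let $\lambda_j$ be the strictly largest dynamical degree. Then $j\ge1$, since $\lambda_0=1\le\lambda_k$. If $j=k$, then $H^{2j}$ is a line on which $f^*$ acts by $\lambda_k$. If $j<k$, then $\lambda_j^2>\lambda_{j-1}\lambda_{j+1}$, and Theorem 1(b) applies to $H^{2j}$.

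For the other degrees, use Dinh's inequality [Di]: the spectral radius of $f^*$ on $H^{r,s}$ is at most $\sqrt{\lambda_r\lambda_s}$. This is less than $\lambda_j$ whenever $(r,s)\neq(j,j)$. ∎

## 6. Proof of Theorem 3

We twist $f$ by powers of Frobenius, a device also used in [Xie]. We then detect multiplicities by applying Proposition 9 to two products of diagonals in $X^4$.

**Step 1: reduction to a finite field.** Spread out $(X,f,\omega)$ over a finitely generated $\mathbb Z[1/\ell]$-algebra, and specialize at a general closed point. The numbers $d_j(n)$ are unchanged. By smooth and proper base change, so is the action of $f^*$ on cohomology. We may thus assume that $(X,f,\omega)$ is defined over a finite field $\mathbb F_{\mathfrak q}$, and work over its algebraic closure.

Write $H^i=H^i_{\text{ét}}(X,\overline{\mathbb Q}_\ell)$, viewed as a complex vector space, and trivialize Tate twists. The operator $f^*$ is invertible on $H^*$, since $f_*f^*=\deg f$. The Frobenius endomorphism $F$ commutes with $f$, has degree $\mathfrak q^k$, and satisfies $F^*\omega=\mathfrak q\,\omega$. By Deligne's theorem [De], its eigenvalues on $H^i$ have modulus $\mathfrak q^{i/2}$.

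The space $N^p(X)\otimes\overline{\mathbb Q}_\ell$ is an $f^*$-equivariant quotient of the span of the cycle classes in $H^{2p}$. So, by Theorem 1(b), $\lambda_p$ is an eigenvalue of $f^*$ on $H^{2p}$.

**Step 2: the twist.** Choose a rational number $t=m/r$, with $m\in\mathbb Z$ and $r\ge1$, such that
$$\lambda_{p-1}/\lambda_p<\mathfrak q^{\,t}<\lambda_p/\lambda_{p+1}.$$
Put
$$T=(f^*)^r(F^*)^m,\qquad\sigma_j=(\lambda_j\,\mathfrak q^{\,tj})^r,\qquad\eta=\frac{\max(\sigma_{p-1},\sigma_{p+1})}{\sigma_p}<1.$$
By log-concavity, $\sigma_j\le\eta\sigma_p$ for all $j\ne p$.

Triangularize $f^*$ and $F^*$ simultaneously. The eigenvalues of $T$ on $H^i$ then have moduli
$$\big(|\chi|\,\mathfrak q^{\,ti/2}\big)^r,\tag{6.1}$$
where $\chi$ runs with multiplicity over the eigenvalues of $f^*$ on $H^i$. Excluding finitely many $t$, we assume that eigenvalues of $T$ in different degrees have different moduli. Set
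$$L(n)=\sum_i(-1)^i\operatorname{tr}(T^n|H^i).$$

**Step 3: an inequality for traces.** Write $m=m_+-m_-$ with integers $m_\pm\ge0$. Put $u=f^rF^{m_+}$, $v=F^{m_-}$ and $D=\deg v$.

Let $\Delta\subset X\times X$ be the diagonal. The correspondence $R=(u^n\times v^n)^*\Delta$ acts on cohomology as
$$(u^n)^*(v^n)_*=D^nT^n.$$
Denote by $R_{ij}$ and $\Delta_{ij}$ the pullbacks of $R$ and $\Delta$ by $(\mathrm{pr}_i,\mathrm{pr}_j):X^4\to X^2$.

Apply Proposition 9 in the middle codimension $2k$ of $Y=M=X^4$, with $\omega_Y=\sum\mathrm{pr}_i^*\omega$ and
$$g=u^n\times v^n\times u^n\times v^n,\qquad h=v^n\times u^n\times v^n\times u^n,$$
$$\alpha=\beta=\Delta_{12}\Delta_{34},\qquad\alpha'=\beta'=\Delta_{14}\Delta_{23}.$$
We have
$$g^*\alpha=R_{12}R_{34},\quad g^*\alpha'=R_{14}R_{32},\quad h^*\beta=R_{21}R_{43},\quad h^*\beta'=R_{41}R_{23}.$$
The composition rule and the Lefschetz trace formula for correspondences [Kl, §1.3] give
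$$[\alpha,\beta]=[\alpha',\beta']=D^{4n}L(2n)^2,\qquad[\alpha,\beta']=[\alpha',\beta]=D^{4n}L(4n).$$

Next,
$$(u^n)^*\omega^j\cdot(v^n)^*\omega^{k-j}=D^n\mathfrak q^{\,nmj}d_j(rn)=(D\sigma_j)^n\exp(o(n)).$$
The number $I_l$ is a fixed linear combination of products of four such numbers, with indices satisfying $j_1-j_2+j_3-j_4=l-2k$. If $l=2k\pm1$, at least one index differs from $p$. Therefore
$$I_{2k}\le(D\sigma_p)^{4n}\exp(o(n)),\qquad I_{2k\pm1}\le\eta^n(D\sigma_p)^{4n}\exp(o(n)).$$
Thus (4.1) becomes
$$\big|L(2n)^4-L(4n)^2\big|\le\sigma_p^{8n}\,\eta^n\exp(o(n)).\tag{6.2}$$

**Step 4: multiplicities.** Let $G\subset\mathbb C^*$ be the group generated by the eigenvalues of $T/\sigma_p$. Choose $N\ge1$ such that $G'=\{z^N:z\in G\}$ is torsion-free. Order $G'$ first by modulus, and break ties by a lexicographic order on $G'\simeq\mathbb Z^\nu$. This total order $\succ$ is compatible with multiplication.

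Let $w_1\succ w_2\succ\cdots$ be the distinct eigenvalues of $U=(T/\sigma_p)^{2N}$ on $H^*$. Each occurs in only one degree. Hence
$$\Lambda(n):=\sigma_p^{-2Nn}L(2Nn)=\sum_j\nu_jw_j^n,$$
where $\nu_j\neq0$ is, up to sign, the algebraic multiplicity of $w_j$. By Step 1 and (6.1), $U$ has an eigenvalue of modulus 1. So $|w_1|\ge1$.

Expand $\Lambda(n)^4-\Lambda(2n)^2=\sum_zc_zz^n$, a finite sum over distinct $z\in G'$. By (6.2), the generating series of this sequence converges in the disc of radius $\eta^{-N}$. Looking at its poles, we get $c_z=0$ whenever $|z|>\eta^N$.

The two largest products of four $w_j$ are $w_1^4$ and $w_1^3w_2$. Each arises in only one way, up to the order of the factors. Every product $w_i^2w_j^2$ other than $w_1^4$ is smaller than $w_1^3w_2$. Consequently
$$c_{w_1^4}=\nu_1^4-\nu_1^2,\qquad c_{w_1^3w_2}=4\nu_1^3\nu_2\ne0.$$
The first coefficient must vanish, so $|\nu_1|=1$. The second gives $|w_2|\le|w_1^3w_2|\le\eta^N$. Thus $U$ has exactly one eigenvalue of modulus greater than $\eta^N$, counted with multiplicity.

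By (6.1), the eigenvalues of $U$ on $H^{2p}$ have moduli $|\chi/\lambda_p|^{2rN}$. It follows that $\chi=\lambda_p$ is simple, and that every other eigenvalue $\chi$ of $f^*$ on $H^{2p}$ satisfies
$$|\chi/\lambda_p|^2\le\eta^{1/r}=\frac{\max(\lambda_{p-1}\mathfrak q^{-t},\ \lambda_{p+1}\mathfrak q^{\,t})}{\lambda_p}.$$
Let $\mathfrak q^{\,t}$ tend to $\sqrt{\lambda_{p-1}/\lambda_{p+1}}$ through admissible values. The right side tends to $\tau/\lambda_p$. Hence $|\chi|\le\sqrt{\lambda_p\tau}$. ∎
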